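\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{defn}[pro]{Definition}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{question}[pro]{Question}
\newtheorem{remark}[pro]{Remark}

\def\HH{{\mathbb H}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\mE{{\mathbb E}}
\def\sP{{\cal P}}
\def\Ric{{\mathrm{Ric}}}
\def\corr{{\mathrm{corr}}}

\begin{document}
\title{Surface Subgroups from Ricci Curvature and the Bottom of the Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed Riemannian manifold with Ricci curvature at least $-K<0$, and let $X$ be a normal cover of $M$ whose deck group $\Gamma$ is word hyperbolic. We prove that if the bottom of the spectrum of $X$ is at least $CK$, then $\Gamma$ contains a quasiconvex closed surface group. The constant $C$ is absolute. In particular it does not depend on the dimension, and nothing is assumed about sectional curvature, asphericity or symmetry. The surface is assembled from pairs of Brownian bridges, and is found as a random periodic apartment in a hyperbolic building.
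\end{abstract}

\section{Introduction}

Bowen \cite{Bow1} counted immersed pairs of pants in a hyperbolic surface, in the hope that such pieces could be glued into closed surfaces of controlled geometry. Kahn and Markovic carried out this gluing and proved the surface subgroup conjecture \cite{KM1} and the Ehrenpreis conjecture \cite{KM2}. Behind the first of these stands a more general problem, usually attributed to Gromov.

\begin{question}\label{q:gromov}
Does every one-ended word hyperbolic group contain the fundamental group of a closed surface of genus at least $2$?
\end{question}

The pants construction has been extended to many other lattices in Lie groups \cite{Ham}, \cite{KW}, \cite{KLM}, \cite{KR}. It depends on homogeneity in two ways. There is a totally geodesic plane for the surface to imitate, and there is a mixing homogeneous flow that supplies the pants evenly. In variable curvature neither is available. By quite different methods, question \ref{q:gromov} has been answered for random groups \cite{CW} and for graphs of free groups with cyclic edge groups \cite{Wil}.

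Here we answer it under one inequality between two basic invariants of a Riemannian metric.

\subsection{Surface Subgroups}

For a complete Riemannian manifold $X$, let $\lambda_0(X)$ be the bottom of the $L^2$ spectrum of $-\Delta$. A \emph{surface group} is the fundamental group of a closed orientable surface of genus at least $2$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $M$ be a closed Riemannian manifold with $\Ric\ge -K$, where $K>0$. Let $X\to M$ be a connected normal cover whose deck group $\Gamma$ is word hyperbolic. If
\[
\lambda_0(X)\ge CK,
\]
then $\Gamma$ contains a quasiconvex surface group.
\end{thm}

The hypothesis is invariant under scaling. In dimension $n$ the ratio $\lambda_0(X)/K$ is at most $(n-1)/4$, which is its value for hyperbolic space \cite{Che}. The theorem asks only that this ratio exceed a fixed number, however large $n$ may be.

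\begin{cor}\label{cor:negative}
There is an absolute constant $c>0$ such that, in each of the following cases, the fundamental group of the closed $n$-manifold $M$ contains a quasiconvex surface group.
\begin{enumerate}
\item The sectional curvature is at most $-1$ and $\Ric\ge -c(n-1)^2$, where $n\ge2$.
\item $\pi_1(M)$ is hyperbolic, $M$ is Einstein with $\Ric=-K<0$, and the sectional curvature lies in $[-cK,0]$.
\end{enumerate}
\end{cor}

The first case allows individual sectional curvatures of order $-n^2$. Read in the other direction, theorem \ref{thm:main} is an eigenvalue estimate in which the dimension does not appear.

\begin{cor}\label{cor:free}
Let $M$ be closed with $\Ric\ge -K$, $K>0$. If the deck group of a normal cover $X\to M$ is virtually free, or is a counterexample to question \ref{q:gromov}, then $\lambda_0(X)<CK$.
\end{cor}

The form of the hypothesis is optimal, in that $C$ cannot be replaced by a function of $n$ tending to zero. Indeed, a closed hyperbolic surface has a cover with nonabelian free deck group. This cover has $\lambda_0>0$ \cite{Bro}, and taking the product with a flat torus changes neither $\lambda_0$ nor $K$.

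The constant produced by the proof is very large, and the hypothesis can hold only when $n\ge 4C+1$. So the theorem does not recover the three-dimensional result of \cite{KM1}. Nor does it settle question \ref{q:gromov} for all negatively curved manifolds.

\subsection{Closing Up Polygons}

The gluing step is a statement about groups, with no Riemannian geometry in it.

\begin{defn}\label{defn:system}
A \emph{system of $p$-gons} over a group $\Gamma$ consists of a set $V$, on which $\Gamma$ acts freely with finitely many orbits, and a nonzero $\Gamma$-invariant function $\nu:V^{\Z/p}\to\Q_{\ge0}$ supported on finitely many orbits. We regard $\nu$ as a measure. \emph{Side $i$} of the polygon $(v_j)_{j\in\Z/p}$ is the pair $(v_i,v_{i+1})$. The system is \emph{$\epsilon$-good} if
\begin{itemize}
\item[(a)] for every $i$, the vertices $v_{i-1}$ and $v_{i+1}$ are conditionally independent given $v_i$;
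\item[(b)] whenever the cyclic distance $|i-j|$ is at least $2$, all functions $g,g'\in L^2(\nu)$, depending only on side $i$ and side $j$ respectively, satisfy
\[
\Big|\int gg'\,d\nu\Big|\le \epsilon^{|i-j|}\|g\|\,\|g'\|.
\]
\end{itemize}
\end{defn}

In (b) no means are subtracted. When $\Gamma$ is infinite, so is $\nu$, and constants are not square integrable.

\begin{thm}\label{thm:closing}
There is an absolute constant $\epsilon\in(0,1)$ such that a word hyperbolic group contains a quasiconvex surface group whenever it carries an $\epsilon$-good system of $p$-gons for some $p$ divisible by $6$.
\end{thm}

Condition (a) does the work that equidistribution does in the pants construction. It lets us fit copies of the polygons together into a finite complex whose links are complete bipartite graphs. By a theorem of Haglund \cite{Hag}, such a complex carries many closed surfaces. Condition (b) implies that a randomly chosen one is $\pi_1$-injective in $\Gamma$.

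To find the polygons, we join two points of $X$ by two independent Brownian bridges. The Markov property gives (a) everywhere except at the two ends, which are easily repaired. For sides on the same bridge, (b) comes from $\lambda_0$. For sides on different bridges it comes from $\lambda_0$ together with hypercontractivity of the heat kernel, and this is where the Ricci bound is used.

Several ideas come from earlier work. Condition (a) is modelled on Pickard's condition for Markov fields \cite{Pic}. Bowen \cite{Bow2} obtained free subgroups of lattices by passing from invariant measures to periodic points. Futer and Thomas \cite{FT} used Haglund's theorem to find surface subgroups in lattices of right-angled buildings. Proving injectivity by a first moment estimate at a logarithmic scale is in the spirit of Calegari and Walker \cite{CW}.

\subsubsection{Organization of Paper}

\begin{itemize}
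\item section \ref{section:bigons}: Disjoint edges of a Brownian bigon are shown to be almost uncorrelated, and the bigons are replaced by a finite model.
\item section \ref{section:polygons}: The bigons are made into a good system of polygons. Theorem \ref{thm:main} and its corollaries are deduced from theorem \ref{thm:closing}.
\item section \ref{section:closing}: Theorem \ref{thm:closing} is proven.
\item section \ref{section:calculations}: Two elementary lemmas used in section \ref{section:closing} are proven.
\end{itemize}

\section{Notation}\label{section:notation}

In sections \ref{section:bigons} and \ref{section:polygons}, $X\to M$ and $\Gamma$ are as in theorem \ref{thm:main}. We scale the metric so that $K=1$, and write $\lambda=\lambda_0(X)$. The heat semigroup of $X$ is $P_t=e^{t\Delta}$ and its kernel is $k_t(x,y)$. The kernel is continuous, positive, symmetric and $\Gamma$-invariant, and $\int k_t(x,y)\,dy=1$. The norm of $P_t$ on $L^2(X)$ is $e^{-\lambda t}$.

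Our measures on paths are infinite, but their images under the coordinate maps are $\sigma$-finite. So conditional expectations $\mE[\,\cdot\,|\,\cdot\,]$ with respect to coordinates are defined, and are orthogonal projections in $L^2$. The symbol $\|\cdot\|$ denotes an $L^2$ norm or an operator norm. If $e,e'$ are two tuples of coordinates, set
\[
\corr(e,e')=\sup\Big\{\int g(e)g'(e') \ :\ g,g'\ge0,\ \|g(e)\|\le1,\ \|g'(e')\|\le1\Big\}.
\]
This is the norm of the product of the two conditional expectations. Condition (b) of definition \ref{defn:system} says that sides $i$ and $j$ have correlation at most $\epsilon^{|i-j|}$.

Let $\mu$ be a measure on paths $(x_0,\dots,x_\ell)$. Its \emph{bigon measure} is the law of two paths $(x_i)$, $(x'_i)$, each with law $\mu$, which have the same endpoints and are conditionally independent given those endpoints. The two paths are the \emph{strands}. Together they form a cycle with $2\ell$ vertices and $2\ell$ edges. Two edges are \emph{disjoint} if they have no vertex of this abstract cycle in common.

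\section{Brownian Bigons}\label{section:bigons}

Fix an integer $\ell\ge16$. Let $\mu$ be the measure on $X^{\ell+1}$ with density $\prod_{i<\ell}k_1(x_i,x_{i+1})$, and let $\beta$ be its bigon measure.

\subsection{Correlation of Edges}

We use the local hypercontractive inequality \cite[\S5.5]{BGL}. On a complete manifold with $\Ric\ge-1$, if $0<s<t$ and $1<r<q$ satisfy $(r-1)(1-e^{-2t})=(q-1)(1-e^{-2s})$, then for every $g\ge0$,
\begin{equation}\label{eqn:hyper}
\big(P_s\big((P_{t-s}g)^q\big)\big)^{1/q}\le\big(P_t(g^r)\big)^{1/r}
\end{equation}
at every point. This is the integrated form of the local logarithmic Sobolev inequality
\[
P_s(F\log F)-P_sF\log P_sF\le \frac{e^{2s}-1}{2}\,P_s\Big(\frac{|\nabla F|^2}{F}\Big),
\]
which shows that the left side of (\ref{eqn:hyper}) is nondecreasing in $s$ when $(q-1)(1-e^{-2s})$ is held fixed. Neither inequality involves the dimension.

\begin{lem}\label{lem:interpolation}
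There is $\theta\in(0,1)$, depending only on $\ell$, such that every nonnegative $G=G(x_0,x_\ell)\in L^2(\mu)$ satisfies
\[
\big\|\mE[G\,|\,x_0,x_{\ell-1}]\big\|\le\big\|\mE[G\,|\,x_0]\big\|^{\theta}\,\|G\|^{1-\theta}.
\]
\end{lem}

\begin{proof}
Define $r\in(1,2)$ and $\theta$ by
\[
r=1+\frac{1-e^{-2(\ell-1)}}{1-e^{-2\ell}},\qquad \frac1r=\theta+\frac{1-\theta}2.
\]
Fix $x\in X$ and let $g=G(x,\cdot)$. By (\ref{eqn:hyper}) with $q=2$, $s=\ell-1$, $t=\ell$, and then by H\"older's inequality,
\[
P_{\ell-1}\big((P_1g)^2\big)(x)\le\big(P_\ell(g^r)(x)\big)^{2/r}\le\big(P_\ell g(x)\big)^{2\theta}\big(P_\ell(g^2)(x)\big)^{1-\theta}.
\]
The integrals over $x$ of $P_{\ell-1}((P_1g)^2)(x)$, $(P_\ell g(x))^2$ and $P_\ell(g^2)(x)$ are the squares of the three norms in the statement. So the lemma follows by integrating and applying H\"older's inequality again.
\end{proof}

\begin{pro}\label{pro:bigon}
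Under $\beta$, any two disjoint edges have correlation at most $e^{-\theta\lambda}$.
\end{pro}

\begin{proof}
Let $g,g'$ be nonnegative functions of the two edges, of norm at most $1$.

Suppose first that the edges lie on one strand, say $(x_i,x_{i+1})$ and $(x_j,x_{j+1})$ with $j\ge i+2$. Put $a=\mE[g\,|\,x_{i+1}]$ and $b=\mE[g'\,|\,x_j]$. These are functions on $X$ of norm at most $1$. By the Markov property,
\[
\int gg'\,d\beta=\langle a,P_{j-i-1}b\rangle\le e^{-\lambda}.
\]

Now let the edges be $(x_i,x_{i+1})$ and $(x'_j,x'_{j+1})$. We may assume $i\le j$. Disjointness excludes $i=j=0$ and $i=j=\ell-1$, so $j\ge1$ and $i+1\le\ell-1$. Put $G=\mE[g'\,|\,x_0,x_\ell]$ and $b=\mE[g'\,|\,x'_j]$. Then $\|G\|\le1$, and $\mE[G\,|\,x_0]=P_jb$ has norm at most $e^{-\lambda}$. The strands are independent given their endpoints, and $g$ is a function of $x_0,\dots,x_{\ell-1}$. Hence
\[
\int gg'\,d\beta=\int gG\,d\mu=\int g\,\mE[G\,|\,x_0,x_{\ell-1}]\,d\mu.
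\]
By lemma \ref{lem:interpolation} this is at most $e^{-\theta\lambda}$.
\end{proof}

\subsection{A Finite Model}

Let $V$ be a free $\Gamma$-set with finitely many orbits. A \emph{conductance} is a symmetric $\Gamma$-invariant function $w:V^2\to\Q_{\ge0}$, supported on finitely many orbits, with $m(u):=\sum_vw(u,v)>0$ for all $u$. The reversible Markov chain it defines has path measure
\[
\mu_w(u_0,\dots,u_\ell)=m(u_0)\prod_{i<\ell}\frac{w(u_i,u_{i+1})}{m(u_i)}.
\]
Let $\beta_w$ be the bigon measure of $\mu_w$. It has rational values and is supported on finitely many orbits.

\begin{pro}\label{pro:finite}
There are $V$ and $w$ such that, under $\beta_w$, any two disjoint edges have correlation at most $4e^{-\theta\lambda}$.
\end{pro}

\begin{proof}
Since $X$ covers a closed manifold, the standard Gaussian bounds \cite{LY}, \cite{CY}, \cite[Chapter 5]{Dav} give a constant $A=A(X,\ell)$ with
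\[
k_1(x,y)\le Ae^{-d(x,y)^2/5},\qquad k_\ell(x,y)\ge A^{-1}e^{-d(x,y)^2/(3\ell)}.
\]
Write $k_\ell(x,y)$ as the integral of $\prod k_1(x_i,x_{i+1})$ over paths from $x$ to $y$. The paths with some step longer than $R$ contribute at most $\ell Ae^{-R^2/5}$. To see this, bound the factor of the long step and note that the remaining factors integrate to $1$. Let $\kappa>0$ be small compared with $1/\ell$. As $\ell\ge16$ and volume grows at most exponentially, we can choose $R$ so large that:
\begin{itemize}
\item[(i)] if $d(x,y)\le3R$, the paths with all steps of length at most $R$ contribute at least half of $k_\ell(x,y)$;
\item[(ii)] for every $x$, the integral of $k_1(x,y)$ over $d(x,y)>R/\ell$ is at most $\kappa$.
\end{itemize}

Up to a null set, cut a bounded Borel fundamental domain for $\Gamma$ into finitely many cells of positive volume. Let $V$ be the set of their translates. Call two cells adjacent if their distance is at most $R$. Take the cells of diameter at most $R/2$, and so small that $k_1$ varies by a factor of at most $1+\kappa$ on $u\times v$ whenever $u,v$ are adjacent. For adjacent cells let $w(u,v)$ be a rational number within a factor $1+\kappa$ of $\int_{u\times v}k_1$, chosen symmetrically and invariantly. Otherwise let $w(u,v)=0$. By (ii), $m(u)=(1+O(\kappa))\,\mathrm{vol}(u)$.

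Regard $\mu_w$ and $\beta_w$ as measures on tuples of points of $X$, by spreading each atom uniformly over the corresponding product of cells. The density of $\mu_w$ is $1+O(\ell\kappa)$ times that of $\mu$ on paths whose consecutive cells are adjacent, and is zero elsewhere. By (i), the density of its pair of endpoints is at least $(1/2-O(\ell\kappa))k_\ell(x,y)$ when $d(x,y)\le 3R$. The density of a bigon measure is the product of the densities of the strands divided by that of the endpoints. So for small $\kappa$,
\[
\beta_w\le3\beta\quad\text{on the set } U=\{d(x_0,x_\ell)\le3R\}.
\]

Let $g,g'\ge0$ be functions of the pairs of cells at two disjoint edges, of norm at most $1$ for $\beta_w$. Extend them by zero to nonadjacent pairs. Their squared norms for $\beta$ are at most $1+\kappa$, so proposition \ref{pro:bigon} gives
\[
\int_Ugg'\,d\beta_w\le3(1+\kappa)e^{-\theta\lambda}.
\]
Every step has length at most $2R$. So outside $U$, for any given edge, some other step of the same strand is longer than $R/\ell$. By (ii) and the Markov property, the conditional probability of this, given the two cells of that edge, is at most $2\ell\kappa$. By Cauchy--Schwarz, the complement of $U$ contributes at most $2\ell\kappa$ to $\int gg'\,d\beta_w$. Taking $\kappa$ small enough finishes the proof.
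\end{proof}

\section{Constructing Polygons}\label{section:polygons}

A bigon satisfies condition (a) of definition \ref{defn:system} except at the two vertices where its strands meet. We remove these two corners by inserting sides of length zero. Such sides will be rare if $\ell$ is large.

\begin{lem}\label{lem:polygons}
Suppose that disjoint edges have correlation at most $\eta$ under $\beta_w$, and let $p=2\ell+4$. Then there is a system of $p$-gons over $\Gamma$ that satisfies (a), and in which sides $i$ and $j$ have correlation at most
\[
\eta+4/p\quad\text{if } |i-j|\in\{2,3\},\qquad\qquad \eta\quad\text{if }|i-j|\ge4.
\]
\end{lem}

\begin{proof}
List the $2\ell$ vertices of a bigon in cyclic order, and write each of $x_0$ and $x_\ell$ twice. With probability $16/p$, write $x_1$ three times. Otherwise write each of $x_1$ and $x_2$ twice. Then rotate the resulting cyclic list of length $p$ by a uniformly random amount. Call these choices the \emph{pattern}; they are made independently of the bigon. Let $\nu$ be the resulting measure on $V^{\Z/p}$.

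A side is \emph{null} if it joins two copies of one vertex of the bigon, and \emph{ordinary} otherwise. There are four null sides, so a given side is null with probability $a=4/p$. The expected number of pairs of consecutive null sides is $16/p$, so two given consecutive sides are both null with probability $16/p^2=a^2$. Thus, for two consecutive sides, the events of being null are independent.

Given the pattern, an ordinary side has law $w$ and a null side has law $m$ on the diagonal. Two consecutive ordinary sides lie on the same strand, so they form two steps of the reversible chain. It follows that every triple $(v_{i-1},v_i,v_{i+1})$ is distributed as two steps of the stationary chain that stays put with probability $a$ and otherwise moves according to $w$. This proves (a).

Let $|i-j|\ge2$, and let $g,g'\ge0$ be functions of sides $i,j$. For a given pattern, each of the two sides is an edge or a vertex of the $2\ell$-cycle. If these are disjoint, they are contained in disjoint edges. By the hypothesis and Cauchy--Schwarz over the patterns, all such patterns together contribute at most $\eta\|g\|\|g'\|$ to $\int gg'\,d\nu$.

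In the remaining patterns, every side on the shorter arc strictly between $i$ and $j$ is null. No three consecutive sides are null, so this requires $|i-j|\le3$. Whether or not side $i$ is null, its neighbour on that arc is null with conditional probability $a$. So these patterns contribute at most $a\|g\|^2$ to $\int g^2\,d\nu$, and likewise for $g'$. By Cauchy--Schwarz they contribute at most $a\|g\|\|g'\|$ to $\int gg'\,d\nu$.
\end{proof}

\begin{proof}(of theorem \ref{thm:main}, assuming theorem \ref{thm:closing})
Let $\epsilon$ be as in theorem \ref{thm:closing}. Choose $\ell\ge16$ so that $p=2\ell+4$ is divisible by $6$ and $4/p\le\epsilon^3/2$. Let $\theta=\theta(\ell)$ be as in lemma \ref{lem:interpolation}, and choose $C$ with $4e^{-\theta C}\le\epsilon^p/2$. All of these are absolute constants. If $\lambda\ge C$, then proposition \ref{pro:finite} and lemma \ref{lem:polygons} give an $\epsilon$-good system of $p$-gons over $\Gamma$.
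\end{proof}

Corollary \ref{cor:free} is immediate.

\begin{proof}(of corollary \ref{cor:negative})
Let $c=1/(4C)$ and let $X$ be the universal cover. In the first case $\pi_1(M)$ is hyperbolic and $\lambda_0(X)\ge(n-1)^2/4$ by \cite{McK}. So theorem \ref{thm:main} applies with $K=c(n-1)^2$.

In the second case put $b=\sqrt{cK}$, and let $B$ be a Busemann function on $X$. Along a gradient line of $B$, its Hessian $S$ satisfies $0\le S\le b$. The Riccati equation gives
\[
(\mathrm{tr}\,S)'=K-\mathrm{tr}(S^2)\ge K-b\,\mathrm{tr}\,S.
\]
If $\mathrm{tr}\,S$ were less than $K/b$ anywhere, it would tend to $-\infty$ in backward time. Hence $\Delta B\ge K/b$. For compactly supported smooth $f$,
\[
\frac Kb\|f\|^2\le\int f^2\Delta B=-2\int f\langle\nabla f,\nabla B\rangle\le2\|f\|\|\nabla f\|.
\]
So $\lambda_0(X)\ge K^2/(4b^2)=CK$.
\end{proof}

\section{Closed Surfaces}\label{section:closing}

In this section $\Gamma$ is word hyperbolic, $p$ is divisible by $6$, and $\nu$ is an $\epsilon$-good system of $p$-gons with $\epsilon<1/4$. Let $\sP$ be the support of $\nu$. Let $E_i$ be the conditional expectation on $L^2(\sP,\nu)$ given side $i$. By (a), both $E_{i-1}E_i$ and $E_iE_{i-1}$ are the conditional expectation given $v_i$. Together with (b), this gives
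\begin{equation}\label{eqn:projections}
E_iE_j=E_jE_i\ \text{ if }|i-j|=1,\qquad \|E_iE_j\|\le\epsilon^{|i-j|}\ \text{ if }|i-j|\ge2.
\end{equation}

\subsection{The Building}

For $q\ge3$, Bourdon's building $I_{p,q}$ is the unique simply connected polygonal complex whose faces are $p$-gons and whose vertex links are complete bipartite graphs $K_{q,q}$ \cite{Bou}. Its faces are called \emph{chambers}. The group
\[
G=\langle\, g_i,\ i\in\Z/p \ \mid\ g_i^q,\ [g_i,g_{i+1}]\,\rangle
\]
acts on it, simply transitively on chambers. When chambers are identified with elements of $G$, those sharing side $i$ with $h$ form the coset $h\langle g_i\rangle$.

\begin{thm}[Haglund \cite{Hag}]\label{thm:haglund}
If $p\ge6$, any two uniform lattices in $\mathrm{Aut}(I_{p,q})$ have finite index subgroups that are conjugate in $\mathrm{Aut}(I_{p,q})$.
\end{thm}

\begin{lem}\label{lem:building}
For some $q\ge3$ there are a finite index subgroup $\Lambda<G$, a homomorphism $\pi:\Lambda\to\Gamma$ and a map $\Psi:G\to\sP$ such that
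\begin{itemize}
\item $\Psi(\gamma h)=\pi(\gamma)\Psi(h)$ for all $\gamma\in\Lambda$ and $h\in G$;
\item for all $h$ and $i$, if $k$ is uniform in $\Z/q$, then the law of $\Psi(hg_i^k)$ is $\nu$ conditioned on having the same side $i$ as $\Psi(h)$.
\end{itemize}
\end{lem}

\begin{proof}
Choose an orbit $\tau\in\Gamma\backslash\sP$ with probability proportional to the value of $\nu$ on its elements. It determines the orbit $a_i$ of vertex $i$ and the orbit $e_i$ of side $i$. Since $\Gamma$ acts freely on $V$, (a) says that $e_{i-1}$ and $e_i$ are independent given $a_i$.

A random variable with finitely many values and rational law can be \emph{refined} to a uniform one. To do so, attach to it an integer chosen uniformly from a range whose size is proportional to the probability of the observed value, and otherwise independently of all earlier choices. We do this three times.
\begin{enumerate}
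\item Refine each $a_i$ to $\hat a_i$, uniform on $n_0$ values.
\item Refine each triple $(\hat a_i,e_i,\hat a_{i+1})$ to $\hat e_i$, uniform on $n_0q_0$ values.
\item Refine $(\tau,(\hat e_i)_{i\in\Z/p})$ to $\hat\tau$, uniform on $n_0q_0^2m$ values, with $m\ge2$.
\end{enumerate}
Here $n_0,q_0,m$ are sufficiently divisible integers that do not depend on $i$. Given $\hat a_i$, the variables $\hat e_{i-1}$ and $\hat e_i$ are still independent, and each is uniform on $q_0$ values. So each of the $n_0q_0^2$ compatible pairs $(\hat e_{i-1},\hat e_i)$ arises from exactly $m$ values of $\hat\tau$. For each $i$, choose a function $c_i(\hat\tau)\in\Z/m$ that is bijective on each of these $m$-element sets. Note also that the law of $\tau$ given $\hat e_i$ is its law given $e_i$.

Define a finite complex $B$ as follows. Its vertices of type $i$ are the values of $\hat a_i$. Its edges of type $i$ are the triples $(\hat e_i,y,y')$ with $y,y'\in\Z/m$. Such an edge joins the vertices $\hat a_i,\hat a_{i+1}$ recorded in $\hat e_i$. Its faces are the pairs $(\hat\tau,z)$, where $z\in(\Z/m)^{\Z/p}$ satisfies $z_{i+3}=z_i$ for all $i$. Side $i$ of this face is the edge
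\[
\big(\hat e_i(\hat\tau),\ c_i(\hat\tau)-z_i,\ z_{i+1}\big).
\]

Any two edges of types $i-1$ and $i$ with a common vertex lie in exactly one face. Indeed, they prescribe $z_i$ and $c_i(\hat\tau)-z_i$, hence $c_i(\hat\tau)$, hence $\hat\tau$. They then prescribe $z_{i-1}$ and $z_{i+1}$, and so all of $z$. Thus every link of $B$ is $K_{q,q}$ with $q=q_0m^2$. Moreover, among the faces containing a given edge $(\hat e_i,y,y')$, each $\hat\tau$ compatible with $\hat e_i$ occurs exactly $m$ times. So for a uniformly random such face, $\tau$ has its conditional law given $e_i$.

Each cell of $B$ has an underlying $\Gamma$-orbit of vertices, sides or polygons. The pairs consisting of a cell and an element of its orbit form a covering space of $B$ with a free action of $\Gamma$. Let $B_0$ be a component of $B$. Its universal cover is $I_{p,q}$, which maps to this covering space equivariantly for a homomorphism $\pi:\pi_1(B_0)\to\Gamma$. This assigns a polygon $\Psi(h)\in\sP$ to each chamber $h$, with the required conditional laws.

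By theorem \ref{thm:haglund}, after conjugating the action of $G$ we may assume that $\Lambda=G\cap\pi_1(B_0)$ has finite index in $G$. The types of the vertices and edges of the building are determined by those of one chamber. So after a dihedral renumbering of the $g_i$, the types coming from $G$ and from $B$ agree.
\end{proof}

\subsection{Random Apartments}

Let $W_6$ be the reflection group of the regular right-angled hexagon in $\HH^2$. Its sides have length $\mathrm{arccosh}\,2<3/2$. Reflect the hexagon repeatedly across opposite sides to form a row of $(p-4)/2$ hexagons. Their union $Q$ is a convex right-angled $p$-gon whose sides have length at most $3$. We use this shape so that the exponential rates below do not depend on $p$.

Let $W<W_6$ be the group generated by the reflections $s_i$, $i\in\Z/p$, in the sides of $Q$. The \emph{tiles} $uQ$, $u\in W$, tessellate $\HH^2$. A \emph{wall} is the fixed line of a reflection in $W$, and a \emph{half-plane} is one side of a wall. The next lemma is proven in section \ref{section:calculations}.

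\begin{lem}\label{lem:walls}
There is an absolute constant $C_1$ such that for every $L\ge1$ there is a torsion-free, orientation-preserving subgroup $N<W$ of index at most $e^{C_1L}$ with the following property. Two distinct half-planes whose walls meet a common ball of radius $L$ are never in the same $N$-orbit.
\end{lem}

Fix a large $L$ and such an $N$. Label the half-planes by nonzero elements $\alpha(H)\in\Z/q$, so that $\alpha$ is $N$-invariant and opposite half-planes have opposite labels. This is possible because no element of $N$ exchanges the sides of a wall. Choose $\alpha$ uniformly at random. Then labels at different $N$-orbits of walls are independent. Define $\Phi:W\to G$ by
\[
\Phi(1)=1,\qquad \Phi(us_i)=\Phi(u)\,g_i^{\alpha(H)},
\]
where $H$ is the half-plane containing $uQ$ but not $us_iQ$. This respects the relations $s_i^2$, since opposite half-planes have opposite labels. It respects the relations $(s_is_{i+1})^2$, since a loop around a vertex crosses each of two walls once in each direction and $g_i$ commutes with $g_{i+1}$. So $\Phi$ is well defined. By invariance of $\alpha$,
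\begin{equation}\label{eqn:equivariant}
\Phi(\gamma u)=\Phi(\gamma)\Phi(u)\qquad(\gamma\in N,\ u\in W).
\end{equation}

Fix a word metric $d$ on $\Gamma$ and an equivariant map $\sP\to\Gamma$. Let $f:G\to\Gamma$ be its composition with $\Psi$. Since $\sP$ has finitely many orbits, $f$ takes chambers with a common side to points a bounded distance apart. Below, $A$ denotes constants that may depend on all the data except $L$ and $\alpha$. Choose $c>0$ so small that every ball of radius $cL$ in $\Gamma$ has at most $Ae^{2L}$ elements.

\begin{lem}\label{lem:probability}
Suppose the tiles $uQ$ and $u'Q$ contain points whose distance lies in $[L/18,L]$. Then for each $h\in G$, the probability that
\begin{equation}\label{eqn:bad}
d\big(f(h),\,f(h\,\Phi(u)^{-1}\Phi(u'))\big)\le cL
\end{equation}
is at most $Ae^L(4\epsilon)^{L/216}$.
\end{lem}

\begin{proof}
Move the two points slightly, so that they are interior to their tiles and the segment between them misses all vertices of the tiling. Let $i_1,\dots,i_k$ be the types of the sides it crosses. Put $d_j=|i_j-i_{j+1}|\ge1$ and $D=\sum_{j<k}d_j$. Between the $j$th crossing and the next, the segment has length at most $3(d_j+1)\le6d_j$. Its two end pieces have bounded length. Hence
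\[
D\ge L/108-A,\qquad k\le D+1.
\]

We claim that $\|E_{i_j}E_{i_{j+1}}E_{i_{j+2}}\|\le\epsilon^{(d_j+d_{j+1})/2}$. If $\max(d_j,d_{j+1})\ge2$, this follows from (\ref{eqn:projections}). Suppose $d_j=d_{j+1}=1$. Then $i_{j+2}\ne i_j$, for otherwise the segment would cross one wall twice. So $|i_j-i_{j+2}|=2$. The middle factor commutes with the other two, and the norm is at most $\epsilon^2$. This proves the claim. As $E_i^2=E_i$, the product $T=E_{i_1}\cdots E_{i_k}$ can be written as a product of such triples overlapping at their ends, with at most one $d_j$ left over. Therefore
\[
\|T\|\le\epsilon^{(D-p)/2}.
\]

We have $\Phi(u)^{-1}\Phi(u')=g_{i_1}^{\alpha_1}\cdots g_{i_k}^{\alpha_k}$, where the $\alpha_j$ are labels at the walls crossed. By lemma \ref{lem:walls} these are independent, and each is uniform on the nonzero elements of $\Z/q$. So any event has probability at most $2^k$ times what it would have if the $\alpha_j$ were uniform on all of $\Z/q$. In the latter case, lemma \ref{lem:building} says that the polygons $\Psi(hg_{i_1}^{\alpha_1}\cdots g_{i_j}^{\alpha_j})$ form a Markov chain with transition operators $E_{i_1},\dots,E_{i_k}$.

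Let $\chi$ be the indicator function of the polygons whose image in $\Gamma$ is within $cL$ of $f(h)$. Then $\|\chi\|\le Ae^L$. Since $\nu$ is bounded below on $\sP$, the probability of (\ref{eqn:bad}) is at most
\[
2^k\,(T\chi)(\Psi(h))\le A\,2^k\|T\|\,\|\chi\|\le Ae^L(4\epsilon)^{D/2}\le Ae^L(4\epsilon)^{L/216}.\qedhere
\]
\end{proof}

\subsection{Proof of theorem \ref{thm:closing}}

We need a form of the local-to-global principle in which the ratio between the scales tested does not depend on the quasigeodesic constants. For a path $\sigma$ and an interval $J=[s,t]$, let the \emph{slope} of $J$ be $d(\sigma(s),\sigma(t))/(t-s)$. The next lemma is proven in section \ref{section:calculations}.

\begin{lem}\label{lem:slope}
Given $\delta,R,c>0$, the following holds for all large $L$. Let $\sigma$ be an $R$-Lipschitz path in a $\delta$-hyperbolic geodesic space. If every interval with length in $[L/18,L]$ has slope at least $c$, then every longer interval has slope at least $c/2$.
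\end{lem}

\begin{proof}(of theorem \ref{thm:closing})
The event (\ref{eqn:bad}) depends only on the coset $\Lambda h$ and, by (\ref{eqn:equivariant}), on the $N$-orbit of $(u,u')$. At most $Ae^L$ tiles come within distance $L$ of a given tile. So lemma \ref{lem:probability} concerns at most $Ae^{(C_1+1)L}$ different events. The probability that at least one occurs is at most
\[
Ae^{(C_1+2)L}(4\epsilon)^{L/216}.
\]
Set $\epsilon=\frac14e^{-216(C_1+3)}$, an absolute constant. The bound becomes $Ae^{-L}$. So for every large $L$ there is a labelling $\alpha$ for which none of the events occurs.

For such a labelling define $F:\HH^2\to\Gamma$ by $F(x)=f(\Phi(u))$, where $uQ$ is a tile containing $x$. Taking $h=\Phi(u)$ in (\ref{eqn:bad}) shows that $d(F(x),F(y))>cL$ whenever the distance from $x$ to $y$ lies in $[L/18,L]$. Along any geodesic of $\HH^2$, the map $F$ stays within a bounded distance of an $R$-Lipschitz path in the Cayley graph of $\Gamma$. Neither this bound nor $R$ depends on $L$ or $\alpha$. So for large $L$ these paths satisfy the hypothesis of lemma \ref{lem:slope} with $c/2$ in place of $c$. It follows that $F$ is a quasi-isometric embedding.

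By (\ref{eqn:equivariant}), $\Phi$ restricts to a homomorphism $N\to G$. The preimage $N'$ of $\Lambda$ has finite index in $N$, so it is a surface group. For $\gamma\in N'$ we have $f(\Phi(\gamma))=\pi(\Phi(\gamma))f(1)$. Hence the homomorphism $\pi\circ\Phi:N'\to\Gamma$ is a quasi-isometric embedding. Its kernel is finite, and therefore trivial. Its image is a quasiconvex surface group in $\Gamma$.
\end{proof}

\section{Calculations}\label{section:calculations}

\subsection{Separating Walls}

\begin{proof}(of lemma \ref{lem:walls})
We use the geometric representation of $W_6$ on $\Z^6$ \cite[Chapter 5]{Hum}. The $i$th generator sends the basis vector $b_i$ to $-b_i$. It fixes $b_j$ if sides $i,j$ of the hexagon are adjacent, and otherwise sends $b_j$ to $b_j+2b_i$. So each generator has $\ell^1$ operator norm at most $3$. The half-planes bounded by reflection lines of $W_6$ correspond bijectively and equivariantly to the roots $ub_i$, $u\in W_6$.

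Consider a ball of radius $L\ge1$ centered in the base hexagon. A reflection line that meets it contains a side of a hexagon of word length at most $C_0L$, where $C_0$ is absolute. The two corresponding roots have norm at most $3^{C_0L}$. So distinct half-planes whose lines meet the ball have roots that are incongruent modulo $3^j$, where $j=\lceil C_0L\rceil+1$.

Let $N_0$ be the kernel of $W_6\to GL_6(\Z/3^j)$. It has index at most $3^{36j}$ and is torsion-free by Minkowski's lemma. Its elements have determinant $1$, so they preserve orientation. It has the required property for balls centered in the base hexagon, and hence for all balls, because it is normal. Take $N=N_0\cap W$.
\end{proof}

\subsection{Slopes}

\begin{proof}(of lemma \ref{lem:slope})
In a $\delta$-hyperbolic space, a geodesic joining the ends of a path of length at most $t$, where $t\ge2$, lies within $O(\log t)$ of that path \cite[III.H.1.6]{BH}. Consider an interval of length $t>L$, say $[0,t]$. Let $D=O(\log t)$ be such a bound, valid for all paths of length at most $2Rt$. For large $L$ we have $2D\le Rt$.

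Claim: there is a subinterval with length in $[t/18,2t/3]$ whose slope exceeds that of $[0,t]$ by at most $54D/t$.

Let $\xi$ be a geodesic from $\sigma(0)$ to $\sigma(t)$. Suppose that $\sigma(s)$ is within $D$ of $\xi$ for some $s\in[t/3,2t/3]$. Then
\[
d(\sigma(0),\sigma(s))+d(\sigma(s),\sigma(t))\le d(\sigma(0),\sigma(t))+2D,
\]
so one of $[0,s]$ and $[s,t]$ will do.

Otherwise $\xi$ is covered by the closed $D$-neighbourhoods of $\sigma([0,t/3])$ and $\sigma([2t/3,t])$. Since $\xi$ is connected, there are $a\le t/3$ and $b\ge2t/3$ with $d(\sigma(a),\sigma(b))\le2D$. Divide $[a,b]$ into equal thirds $J_1,J_2,J_3$, and let $\xi'$ be a geodesic joining the ends of $\sigma(J_2)$. It lies within $D$ of $\sigma(J_2)$. Its ends are also joined by the path made of $\sigma(J_1)$, a geodesic from $\sigma(a)$ to $\sigma(b)$, and $\sigma(J_3)$. So it lies within $2D$ of $\sigma(J_1)\cup\sigma(J_3)$. By connectedness, some point of $\xi'$ is within $2D$ of both of these sets.

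We obtain $t_i\in J_i$ such that $d(\sigma(t_1),\sigma(t_2))$ and $d(\sigma(t_2),\sigma(t_3))$ are at most $3D$. Both $[t_1,t_2]$ and $[t_2,t_3]$ have length at most $2t/3$. Since $t_3-t_1\ge t/9$, one of them has length at least $t/18$. Its slope is at most $54D/t$. This proves the claim.

Apply the claim repeatedly, stopping at the first interval of length at most $L$. That interval has length at least $L/18$, so its slope is at least $c$. The lengths decrease geometrically, so the total increase in slope is $O((\log L)/L)$. For large $L$ this is less than $c/2$.
\end{proof}

\end{document}
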